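\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\WR}{\mathcal{WR}}
\newcommand{\M}{\mathbb M}
\newcommand{\LL}{\mathrm L^2}
\DeclareMathOperator{\Ad}{Ad}
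\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Property (T) factors with prescribed symmetry groups]{Embedding universality for property (T) II$_1$ factors with prescribed symmetry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a countable group $\Gamma$ and a countable subgroup $F$ of $\mathbb R_{>0}$, we embed every separable tracial von Neumann algebra into a property (T) II$_1$ factor whose outer automorphism group is $\Gamma$ and whose fundamental group is $F$. In particular, countability, established by Connes, is the only restriction on this pair of invariants. The main new tool is a cut-and-glue construction of actions of hyperbolic groups on infinite tensor products.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

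The two classical symmetry groups of a II$_1$ factor $P$ are its outer automorphism group $\Out(P)$ and its fundamental group $\cF(P)=\{t>0\mid P^t\cong P\}$. Connes \cite{Co80} discovered that both are countable when $P$ is the von Neumann algebra of an icc Kazhdan group. The same is true for every II$_1$ factor with property (T) in the sense of Connes and Jones \cite{CJ85} (see \cite[Section 12.1]{BO08}).

Despite this rigidity, property (T) factors have arbitrary subalgebras. Chifan, Drimbe and Ioana \cite[Theorem A]{CDI22} showed that each separable tracial von Neumann algebra is contained in a property (T) II$_1$ factor $P$, and that one can arrange $\Out(P)=\{e\}$ and $\cF(P)=\{1\}$. We prove that the two invariants can be prescribed freely and simultaneously.

\begin{main}\label{A}
Let $\Gamma$ be a countable group and $F<\mathbb R_{>0}$ a countable subgroup. Then every separable tracial von Neumann algebra embeds into a II$_1$ factor $P$ with property (T) such that
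$$\Out(P)\cong\Gamma\qquad\text{and}\qquad\cF(P)=F.$$
\end{main}

Forgetting the embedding, we obtain a full converse to Connes' theorem.

\begin{mcor}\label{B}
A group $\Gamma$ and a subgroup $F<\mathbb R_{>0}$ are the outer automorphism group and the fundamental group of one II$_1$ factor with property (T) if and only if both are countable.
\end{mcor}

Let us compare this with earlier work. Without property (T), Popa \cite{Po03} realized all countable subgroups of $\mathbb R_{>0}$ as fundamental groups. The first property (T) factors with trivial fundamental group appeared in \cite{CDHK20}. Chifan, Ioana, Osin and Sun \cite{CIOS23} then proved the case $F=\{1\}$ of Corollary \ref{B}, using group factors. Whether a property (T) factor can have nontrivial fundamental group remained open until very recently, when Suzuki \cite{Su26} constructed, for each $x\in\mathbb Q_{>0}$, a property (T) factor $P$ with $x\in\cF(P)$. He asked whether $\cF(P)$ can fail to be finitely generated, and whether it can contain an irrational number. Corollary \ref{B} answers both questions positively. To our knowledge, it also gives the first exact computations of nontrivial fundamental groups of property (T) factors. The one-sided fundamental semigroup, which records embeddings $P\hookrightarrow P^t$, behaves differently: it can equal $\mathbb R_{>0}$ \cite{CDI26}.

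Our main new ingredient is the following result. An automorphism of an infinite tensor product is \emph{finitely supported} if it has the form $\gamma\otimes\id$, where $\gamma$ acts on finitely many tensor factors.

\begin{main}\label{C}
Let $H$ be a non-elementary hyperbolic group, $(\cA,\psi)$ a von Neumann algebra with a faithful normal state, and $J$ a countably infinite set. Let $\Lambda$ be a countable group of finitely supported state preserving automorphisms of $\cA^J=\overline{\bigotimes}_J(\cA,\psi)$. Then there is a state preserving action $\alpha$ of $H$ on $\cA^J$ such that $[\Lambda,\Lambda]\subset\alpha(H)$.

Moreover, if $\gamma\in\Aut(\cA,\psi)$ and $\gamma^{\otimes J}$ commutes with $\Lambda$, then it commutes with $\alpha(H)$.
\end{main}

\subsection*{Comments on the proof of Theorem \ref{A}}
As in \cite{Po03}, the group $F$ enters as the point spectrum of a product state whose centralizer is the hyperfinite II$_1$ factor $R$. Any state preserving action gives a crossed product of $R$ which, when it is a factor, has $F$ inside its fundamental group. The Bernoulli actions used in \cite{Po03} admit deformations, so their crossed products do not have property (T). We instead use Theorem \ref{C} to produce an action of a property (T) group for which the representation on $\LL(R)\ominus\mathbb C1$ is \emph{irreducible}. By Schur's lemma, this forces property (T) for the crossed product (Proposition \ref{criterion}).

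To prove Theorem \ref{C}, we start from a wreath-like quotient of $H$ and show that the associated cocycle can be concentrated on a shadow in a hyperbolic Cayley graph. We then cut the graph along several disjoint translates of the shadow and glue across them, much as in the classical slit construction of branched covers.

The moreover part of Theorem \ref{C} lets us keep a commuting Bernoulli action. To it we apply Popa's method for untwisting cocycles \cite{Po01a,Po05}, which gives the upper bounds on both invariants. The scheme of this rigidity argument (locate the core, then untwist a cocycle) is that of \cite{CIOS21} and \cite[Theorem 4.1]{CDI22}. The given algebra is inserted through the wreath-like products of \cite{CDI22}, and $\Gamma$ through a tensor factor taken from \cite{CIOS23}. We do not claim that the resulting factors are group factors.

\section{Preliminaries}

Von Neumann algebras have separable preduals, states are faithful and normal, and actions preserve the given states. For $E\subset J$ we view $\cA^E\subset\cA^J$, and we abbreviate $\cA^j=\cA^{\{j\}}$.

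\subsection{Wreath-like products}
Following \cite{CIOS21}, we write $W\in\WR(A,B)$ if there is an epimorphism $\varepsilon:W\to B$ with kernel $A^{(B)}=\bigoplus_{b\in B}A_b$, where $A_b\cong A$ and $gA_bg^{-1}=A_{\varepsilon(g)b}$ for all $g\in W$ and $b\in B$.

\begin{theorem}[\cite{CIOS21,CIOS23}]\label{CIOS}
Let $A$ be a finitely generated group.
\begin{enumerate}
\item There are an infinite icc hyperbolic group $B$ with $\Out(B)=\{e\}$ and a perfect property (T) group $W\in\WR(A,B)$.
\item Every non-elementary hyperbolic group has a quotient in $\WR(A,C)$, for some non-elementary hyperbolic group $C$.
\item For every countable group $\Gamma$ there is a property (T) II$_1$ factor $Q$ with $\Out(Q)\cong\Gamma$ and $\cF(Q)=\{1\}$.
\end{enumerate}
\end{theorem}

Part (1) is stated in this form in \cite[Theorem 2.2(1)]{CDI22}. Parts (2) and (3) are \cite[Theorem 2.7 and Corollary 2.12]{CIOS23}.

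An action $\kappa$ of a group $W$ on $\cB_0^B$ is \emph{built over} an epimorphism $\varepsilon:W\to B$ if $\kappa_g(\cB_0^b)=\cB_0^{\varepsilon(g)b}$ for all $g$ and $b$.

\begin{proposition}[{\cite[Lemma 3.3 and Proposition 3.8]{CDI22}}]\label{CDI}
Let $W\in\WR(A,B)$ with $B$ infinite, and let $\pi:A\to\cU(M)$ be a homomorphism whose image generates a II$_1$ factor $M$. There are a cocycle action $(\beta,w)$ of $B$ on $M^B$, with $\beta_b$ outer for $b\ne e$, and a homomorphism $\widetilde\pi:W\to\cU(M^B\rtimes_{\beta,w}B)$ such that:
\begin{enumerate}
\item $\widetilde\pi(g)=y_gu_{\varepsilon(g)}$, where $y_g\in\cU(M^B)$ and $(u_b)_{b\in B}$ are the canonical unitaries;
\item $\widetilde\pi(a)=\bigotimes_b\pi(a_b)$ for $a\in A^{(B)}$;
\item the action $\Ad\widetilde\pi$ of $W$ on $M^B$ is built over $\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{mixing}
Let $W$ act on $\cB=\cB_0^B$ by an action built over $\varepsilon:W\to B$, with $B$ infinite. For any unitary representation of $W$ on a Hilbert space $\cH$, the invariant vectors of $\cH\otimes\LL(\cB)$ lie in $\cH\otimes1$.
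\end{lemma}

\begin{proof}
The space is the orthogonal sum, over finite sets $E\subset B$, of the spaces $\cH\otimes\bigotimes_{b\in E}(\LL(\cB_0^b)\ominus\mathbb C1)$. The group permutes these summands, and every $E\neq\emptyset$ has an infinite orbit.
\end{proof}

\subsection{Almost periodic states}
Given $(\cB,\varphi)$ and $\lambda>0$, put
$$\cB(\lambda)=\{x\in\cB\mid\varphi(xy)=\lambda\varphi(yx)\text{ for all }y\in\cB\}.$$
Then $\cB(\lambda)\cB(\mu)\subset\cB(\lambda\mu)$, $\cB(\lambda)^*=\cB(\lambda^{-1})$, and the centralizer $\cB_\varphi=\cB(1)$ is tracial. The \emph{point spectrum} of $\varphi$ is the set of $\lambda$ with $\cB(\lambda)\ne0$. The state is \emph{almost periodic} if the mutually orthogonal spaces $\cB(\lambda)$ span a dense subspace of $\LL(\cB)$.

Every vector $\xi$ in the closure of $\cB(\lambda)$ has a polar decomposition $\xi=v|\xi|$ with $v\in\cB(\lambda)$ and $|\xi|\in\LL(\cB_\varphi)$. Indeed, $\left(\begin{smallmatrix}\cB(1)&\cB(\lambda)\\ \cB(\lambda^{-1})&\cB(1)\end{smallmatrix}\right)$ is a von Neumann algebra with the finite trace $\varphi(x_{11})+\lambda\varphi(x_{22})$.

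\subsection{Intertwining and relative amenability}
Let $P$ be a II$_1$ factor, and let $X\subset pPp$ and $Y\subset P$ be von Neumann subalgebras. We write $X\prec Y$ if a corner of $X$ embeds into $Y$ inside $P$, in the sense of \cite[Theorem 2.1]{Po03}. We write $X\prec^sY$ if $Xp'\prec Y$ for all nonzero projections $p'\in X'\cap pPp$. We use the following standard facts.
\begin{enumerate}[label=(I\arabic*)]
\item If $X\prec Y$, then $Y'\cap P\prec X'\cap pPp$ \cite[Lemma 3.5]{Va07}.
\item If $X\prec Y$ and the normalizer of $X$ has trivial relative commutant in $pPp$, then $X\prec^sY$ \cite[Lemma 2.4]{DHI16}.
\item If $X$ is generated by an increasing sequence of subalgebras $X_k\prec^sY$, then $X$ is amenable relative to $Y$ \cite[Lemmas 2.6 and 2.7]{DHI16}.
\item If $X$ is a property (T) factor which is amenable relative to $Y$, then $X\prec Y$. (The $X$-bimodule $p\LL(\langle P,e_Y\rangle)p$ has almost central vectors, hence a nonzero central one.)
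\item If $X$ is a property (T) factor, $X\prec Y$, and $Y$ is generated by an increasing sequence of subalgebras $Y_k$, then $X\prec Y_k$ for some $k$. (The expectations $E_{Y_k}$ converge uniformly on the unit ball of the embedded corner of $X$.)
\end{enumerate}
Suppose now that $P=Y\rtimes\Sigma$ is a cocycle crossed product. Then $X\prec^sY$ if and only if the truncations of Fourier series to finite subsets of $\Sigma$ converge in $\|\cdot\|_2$ uniformly on the unit ball of $X$. It is enough to check this on a group of unitaries generating $X$ (see \cite[Section 2]{Va10}). This has two consequences.
\begin{enumerate}[label=(I\arabic*),start=6]
\item If $X_1,X_2\subset pPp$ commute, $X_1\prec^sY$ and $X_2\prec^sY$, then $X_1\vee X_2\prec^sY$.
\item If $\Sigma=\Sigma_1\times\Sigma_2$ and $X\prec^sY\rtimes\Sigma_i$ for $i=1,2$, then $X\prec^sY$.
\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.4]{PV12}}]\label{PV}
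Let $P=Y\rtimes B$ be a cocycle crossed product by a non-elementary hyperbolic group. If $X\subset pPp$ is amenable relative to $Y$, then either $X\prec Y$, or the normalizer of $X$ in $pPp$ generates an algebra which is amenable relative to $Y$.
\end{theorem}

The results of \cite{Va10,PV12} are stated for genuine actions. As usual, the cocycle versions follow by applying them to the trivial action on $P$, through the embedding $P\to P\ot\mathrm L(\Sigma)$ given by $yu_g\mapsto yu_g\otimes u_g$.

\begin{corollary}\label{solid}
In the setting of Theorem \ref{PV}, let $X_1,X_2\subset pPp$ be commuting property (T) subfactors. Then $X_1\prec Y$ or $X_2\prec Y$.
\end{corollary}

\begin{proof}
If $X_1\not\prec Y$, there is an abelian subalgebra $X\subset X_1$ with $X\not\prec Y$ \cite[Corollary F.14]{BO08}. Its normalizer contains $\cU(X_2)$. Apply Theorem \ref{PV} and (I4).
\end{proof}

\section{Actions of hyperbolic groups on infinite tensor products}

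In this section we prove Theorem \ref{C}. Fix a finite symmetric generating set $S$ of $H$. Given an epimorphism $\varepsilon:H\to C$, we write $gx=\varepsilon(g)x$ for $g\in H$ and $x\in C$. We equip $C$ with the Cayley graph whose edges join $x$ to $sx$, for $s\in S$. Its metric $d(x,y)=|xy^{-1}|$ is invariant under right translations. A \emph{cocycle} is a map $c:H\times C\to A$ with $c(gh,x)=c(g,hx)c(h,x)$.

\begin{lemma}\label{slit}
Let $A$ be a finitely generated group. There exist an epimorphism $\varepsilon:H\to C$, a cocycle $c:H\times C\to A$, an integer $\ell\geq2$, a finite generating set $\Omega\ni e$ of $C$, a connected set $D\subset C$ and a point $z\in D$ such that:
\begin{enumerate}
\item $H$ has a presentation on $S$ with relators of length at most $\ell$.
\item $c(s,x)=e$ for all $s\in S$ and $x\notin D$.
\item There are $g_1,\dots,g_k\in\ker\varepsilon$ of length at most $\ell$ such that $c(g_i,x)=e$ for $x\ne z$ and the elements $c(g_i,z)$ generate $A$.
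\item If $D^+$ is the $\ell$-neighborhood of $D$, then the sets $D^+b$, $b\in\Omega$, are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{CIOS}(2) there is an epimorphism $g\mapsto\bar g$ from $H$ onto a group in $\WR(A,C)$, with $C$ non-elementary hyperbolic. Let $\varepsilon:H\to C$ be the induced map. Choose a lift $k_x$ of each $x\in C$ to the wreath-like product, with $k_e=e$. Let $c_0(g,x)\in A$ be the coordinate at $e$ of $k_{gx}^{-1}\bar gk_x\in A^{(C)}$. Then $c_0$ is a cocycle. For $g\in\ker\varepsilon$ the function $c_0(g,\cdot)$ has the same finite support as $\bar g$. Choose $g_1,\dots,g_k\in\ker\varepsilon$ mapping to generators of $A_e$. Choose $\ell\geq2$ which bounds their lengths and satisfies (1).

The elements of $C$ with finite conjugacy class form a finite normal subgroup $K$. Take a finite set $\Omega_0\ni e$ which maps injectively onto a generating set of $C/K$. For each $a\in K$, add to it an element of $\langle\Omega_0\rangle a$. Since $C/K$ is infinite, we can do this so that the resulting set $\Omega$ still maps injectively to $C/K$. Then $\Omega$ generates $C$, and $bb'^{-1}$ has infinite conjugacy class for all distinct $b,b'\in\Omega$.

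Parametrize geodesics by arc length, and keep them constant after their endpoints. By hyperbolicity, for every $n$ there is $\nu(n)\geq n$ such that two geodesics whose initial points, and whose terminal points, are at distance at most $n$ stay at distance at most $\nu(n)$ at all times. Choose $r$ such that
\begin{equation}\label{flat}
c_0(g,x)=e\quad\text{whenever }g\in\ker\varepsilon,\ |g|\le2\nu(1)+2\text{ and }|x|>r.
\end{equation}
Put $\nu'=\nu(2\ell+\operatorname{diam}\Omega)$. By B.\,H.~Neumann's lemma, $C$ is not a finite union of cosets of infinite index subgroups. Applying this to the centralizers of the elements $bb'^{-1}$, we find $z\in C$ with
\begin{equation}\label{far}
d(zb,zb')=|zbb'^{-1}z^{-1}|>4r+\nu'\quad\text{for all distinct }b,b'\in\Omega.
\end{equation}
Let $Z$ be the ball of radius $r$ around $z$. Let $D$ be the set of $x\in C$ such that some geodesic from $e$ to $x$ meets $Z$. Then $Z\subset D$, and every point of $D$ is joined to $Z$ inside $D$ by a terminal segment of such a geodesic. So $D$ is connected.

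Put $c_1(g,x)=c_0(g,xz^{-1})$. For each $x\in C$ choose a geodesic from $e$ to $x$, and let $p_x\in H$ be the element represented by its label. Set $f(x)=c_1(p_x,e)$ and define
$$c(g,x)=f(gx)^{-1}c_1(g,x)f(x)=c_1(p_{gx}^{-1}gp_x,e).$$
This is a cocycle, and it satisfies (3).

To prove (2), let $x\notin D$ and $s\in S$. Join the simultaneous vertices of the chosen geodesics to $x$ and $sx$ by paths of length at most $\nu(1)$. This writes $p_{sx}^{-1}sp_x$ as a product of elements $h^{-1}gh$, where $g\in\ker\varepsilon$, $|g|\le2\nu(1)+2$, and $\varepsilon(h)$ lies on the geodesic to $x$. Since $\varepsilon(h)\notin Z$, \eqref{flat} gives $c_1(g,\varepsilon(h))=e$, and hence $c_1(h^{-1}gh,e)=e$. As $c_1(\cdot,e)$ is a homomorphism on $\ker\varepsilon$, we get $c(s,x)=e$.

To prove (4), suppose that $D^+b\cap D^+b'\ne\emptyset$. Then $d(xb,x'b')\le2\ell$ for some $x,x'\in D$. There is a geodesic from $b$ to $xb$ which meets $Zb$, and at time $|z|$ it is within $2r$ of $zb$. The same holds for $b'$ and $x'$. Thus $d(zb,zb')\le4r+\nu'$, and $b=b'$ by \eqref{far}.
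\end{proof}

We now glue across the translates of $D$. Let $\cD$ be a von Neumann algebra with a state, and let $\rho$ be an action of $A$ on $\cD^\Omega$. For $x\in C$, let $\rho_x$ be the action on $\cD^C$ obtained by placing $\rho$ on $\cD^{x\Omega}$ through $b\mapsto xb$, and acting trivially elsewhere. For $g\in H$, let $T_g\in\Aut(\cD^C)$ be the shift induced by $x\mapsto gx$. Then $T_g\rho_x(a)T_g^{-1}=\rho_{gx}(a)$.

\begin{proposition}\label{glue}
With the data of Lemma \ref{slit}, the formula
\begin{equation}\label{alpha}
\alpha_s=T_s\circ\prod_{x\in D}\rho_x(c(s,x)),\qquad s\in S,
\end{equation}
defines an action of $H$ on $\cD^C$. Moreover, $\rho_x(A)\subset\alpha(H)$ for every $x\in C$.
\end{proposition}

\begin{proof}
By (4), the sets $x\Omega$, $x\in D^+$, are pairwise disjoint. So the product in \eqref{alpha} is a tensor product of state preserving automorphisms and is well defined. By (2), it does not change if $D$ is replaced by $D^+$.

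For a word $\omega=s_n\cdots s_1$ put $\alpha_\omega=\alpha_{s_n}\cdots\alpha_{s_1}$. Call $x,s_1x,\dots,\omega x$ the $\omega$-path of $x$. Induction on $n$ and the cocycle identity give:
\begin{enumerate}[label=(\alph*)]
\item if the $\omega$-path of $x$ lies in $D^+$, then $\alpha_\omega=T_\omega\rho_x(c(\omega,x))$ on $\cD^{x\Omega}$;
\item if the $\omega$-path of $y$ avoids $D\Omega$, then $\alpha_\omega=T_\omega$ on $\cD^y$.
\end{enumerate}
When $n\le\ell$, every tensor factor $\cD^y$ is covered by (a) or (b). Indeed, if the path of $y$ meets $Db$, then the path of $yb^{-1}$ lies in $D^+$. It follows that $\alpha_\omega=\id$ for every word of length at most $\ell$ which is trivial in $H$. By (1), $\alpha$ is an action of $H$. In the same way, (3) gives $\alpha_{g_i}=\rho_z(c(g_i,z))$. Hence $\rho_z(A)\subset\alpha(H)$.

For $x\in D$ and $s\in S$ we have $\alpha_s\rho_x(A)\alpha_s^{-1}=\rho_{sx}(A)$. Since $D$ is connected, $\rho_x(A)\subset\alpha(H)$ for all $x\in D$.

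Finally, let $\gamma\in\alpha(H)$ be supported on a finite set $E\subset C$, and let $s\in S$. Let $\gamma_0$ be the product of the finitely many $\rho_x(c(s,x))$ with $x\in D$ and $x\Omega\cap E\ne\emptyset$. Then $\gamma_0\in\alpha(H)$ and
$$T_s\gamma T_s^{-1}=\alpha_s\gamma_0^{-1}\gamma\gamma_0\alpha_s^{-1}\in\alpha(H).$$
So the group of finitely supported elements of $\alpha(H)$ is normalized by all shifts. It therefore contains every $\rho_x(A)$.
\end{proof}

\subsection*{Proof of Theorem \ref{C}}
We first use a classical trick of P.~Hall and of B.\,H.~and H.~Neumann. Enumerate $\Lambda=\{a_n\mid n\ge1\}$. Let $t$ be the shift of $\cA^{J\times\mathbb Z}$ in the second coordinate. Let $f$ act as $a_n$ on $\cA^{J\times\{2^n\}}$ for each $n$, and trivially elsewhere. If $n\ne m$, the sets $\{2^i-2^n\mid i\geq1\}$ and $\{2^i-2^m\mid i\geq1\}$ meet only in $0$. Hence the commutator of $t^{-2^n}ft^{2^n}$ and $t^{-2^m}ft^{2^m}$ is $[a_n,a_m]$, placed on $J\times\{0\}$.

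Apply Lemma \ref{slit} to $A=\mathbb F_4$. Put $\cD=\cA^{\mathbb N}$ and identify $\mathbb N\times\Omega$ with $J\times\mathbb Z$. Let $\rho$ send two of the generators of $A$ to $t$ and $f$. Let it send the other two to permutations of $\mathbb N\times\Omega$ generating a group which contains all finitary permutations (a transitive infinite cycle and a transposition of consecutive points). Let $\alpha$ be the action on $\cD^C=\cA^{\mathbb N\times C}$ given by Proposition \ref{glue}.

The group $\alpha(H)$ contains the finitary permutations of $\mathbb N\times x\Omega$ for each $x\in C$. Since $\Omega\ni e$ generates $C$, it contains all finitary permutations of $\mathbb N\times C$. It also contains the copy of $[\Lambda,\Lambda]$ given by one injection $J\to\mathbb N\times C$. Each element of $\Lambda$ is finitely supported, so conjugating by finitary permutations shows that $\alpha(H)$ contains the copy given by any injection. Taking a bijection proves the main assertion.

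If $\gamma^{\otimes J}$ commutes with $\Lambda$, then the diagonal action of $\gamma$ commutes with $\rho(A)$ and with the shifts. By \eqref{alpha}, it commutes with $\alpha(H)$.\qed

\section{Irreducible actions and property (T)}

We begin with a criterion for property (T).

\begin{proposition}\label{criterion}
Let $P$ be a II$_1$ factor generated by a II$_1$ subfactor $R$ and by a representation $(U_g)_{g\in G}$ of a property (T) group which normalizes $R$. If the representation $\Ad U$ of $G$ on $\LL(R)\ominus\mathbb C1$ is irreducible, then $P$ has property (T).
\end{proposition}

\begin{proof}
By \cite[Proposition 4.1]{Po01b}, it is enough to find a nonzero central vector in every $P$-bimodule which has a sufficiently almost central unit vector $\xi$ that is \emph{tracial}, that is, $\|x\xi\|=\|\xi x\|=\|x\|_2$ for all $x\in P$.

Fix $a\in\cU(R)$ with $\tau(a)=0$. Let $\xi_0$ be the projection of $\xi$ onto the $U(G)$-central vectors. Since $G$ has property (T), we may assume that $\|a\xi-\xi a\|<1/10$ and $\|\xi-\xi_0\|<1/10$. The vector $\xi_0$ lies in the closed convex hull of the tracial vectors $U_g\xi U_g^*$. So $\partial(x)=x\xi_0-\xi_0x$ extends to a bounded operator on $\LL(R)\ominus\mathbb C1$. It is $G$-equivariant, and by Schur's lemma $\partial^*\partial$ is scalar. Hence
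$$\|u\xi_0-\xi_0u\|=\|\partial(a)\|\,\|u-\tau(u)\|_2\le3/10\quad\text{for all }u\in\cU(R).$$
The vector of minimal norm in the closed convex hull of $\{u\xi_0u^*\mid u\in\cU(R)\}$ is therefore nonzero. It is central for both $R$ and $U(G)$.
\end{proof}

For the rest of the paper, fix a countable subgroup $F<\mathbb R_{>0}$. Choose a finite or infinite summable sequence $(\mu_n)$ which generates $F$ and has $\mu_1=\mu_2=1$. If $F=\{f_1,f_2,\dots\}$ contains some $t<1$, one can take $1,1,t,f_1t^{k_1},f_2t^{k_2},\dots$ with $k_n$ large. Let $\cN_0$ be the type I factor with the state whose density has eigenvalues proportional to $(\mu_n)$.

For a countably infinite set $I$, the product state $\varphi$ on $\cN_0^I$ is almost periodic, with point spectrum $F$. Its centralizer $R_I$ is generated by the atomic algebras $(\cN_0^E)_\varphi$, for $E\subset I$ finite. It contains unitaries implementing all finitary permutations of $I$, so it has trivial center. Thus $R_I$ is the hyperfinite II$_1$ factor.

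Given an infinite group $B$ and a countably infinite set $J$, put
$$\cN=\cN_0^{B\times J},\qquad R=\cN_\varphi.$$
We call the sets $\{h\}\times J$ \emph{rows} and the sets $B\times\{j\}$ \emph{columns}.

\begin{proposition}\label{irreducible}
Let $B$ be an infinite, perfect, icc hyperbolic group. There is an action $\sigma$ of $B\times B$ on $(\cN,\varphi)$ such that:
\begin{enumerate}
\item $\{e\}\times B$ acts on $\cN=(\cN_0^J)^B$ by the left Bernoulli shift;
\item $\sigma(B\times\{e\})$ contains all even finitary permutations of the columns;
\item the representation of $B\times B$ on $\cH=\LL(R)\ominus\mathbb C1$ is irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cU_0$ be a countable dense subgroup of $\cU(R_J)$ consisting of finitely supported unitaries. Let $\Lambda<\Aut(\cN)$ be generated by:
\begin{itemize}
\item the automorphisms $(\Ad u)^{\otimes B}$, for $u\in\cU_0$;
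\item the finitary permutations of the columns;
\item the column shifts $r_f:(h,j)\mapsto(hf(j)^{-1},j)$, for $f\in B^{(J)}$.
\end{itemize}
Each of these is supported on finitely many columns and commutes with the left Bernoulli shift. Theorem \ref{C}, with $H=B$ and $\cA=\cN_0^B$, gives an action of $B$ which commutes with that shift and whose image contains $[\Lambda,\Lambda]$. This defines $\sigma$, and (1) and (2) hold.

Let $\cW\subset\mathbb B(\LL(\cN))$ be the von Neumann algebra generated by the unitaries implementing $\sigma$. It contains every $r_f$, since $B$ is perfect. Let $\cS$ be the weak closure of $\{\Ad u\mid u\in\cU(R_J)\}$ in $\mathbb B(\LL(\cN_0^J))$. This is a semigroup of contractions fixing $1$, and $\Phi\mapsto\Phi^{\otimes B}$ is weakly continuous on it. The group $[\cU_0,\cU_0]$ is dense in $\cU(R_J)$, because $\bigcup_n\mathrm{SU}(2^n)$ is dense and perfect. Therefore
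\begin{equation}\label{second}
\Phi^{\otimes B}\in\cW\quad\text{for every }\Phi\in\cS.
\end{equation}

The semigroup $\cS$ contains the finitary permutations of $J$. Moving a finite set $I\subset J$ to infinity, we see that it contains the state preserving expectation $E_{J\setminus I}$ onto $\cN_0^{J\setminus I}$. Hence it also contains the expectation $E_\emptyset$ onto $\mathbb C1$.

Moreover, $\cS$ is convex. To see this, let $q_n$ be copies, in distinct tensor factors, of a projection in the centralizer of $\cN_0$ on which the state has value $t\in(0,1)$. For $u,u'\in\cU_0$ we have
$$\Ad(q_nu+(1-q_n)u')\longrightarrow t\Ad u+(1-t)\Ad u'\quad\text{weakly}.$$
So $t\cS+(1-t)\cS\subset\cS$, which implies convexity because $\cS$ is closed.

Put $\cK_0=\LL(R_J)\ominus\mathbb C1$. Let $\cK=\ell^2(B)\otimes\cK_0\subset\cH$ be the closed span of the vectors of $\cH$ supported on a single row. The next two steps prove (3).

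\smallskip\noindent\emph{Step 1. Every $T\in\mathbb B(\cH)$ commuting with $\cW$ acts as a scalar on $\cK$.}

By \eqref{second}, $\cW$ contains $(\frac12\id+\frac12E_\emptyset)^{\otimes B}$. The eigenspace of this operator in $\cH$ for the eigenvalue $\frac12$ is $\cK$. So $T\cK\subset\cK$. On $\cK$, the operator $T$ commutes with the left regular representation on $\ell^2(B)$. It also commutes with the right regular representation, which is obtained as a strong limit of operators $r_f$ with $f$ constant on larger and larger finite sets. As $B$ is icc, $T|_{\cK}=1\otimes T_0$. By \eqref{second}, $T_0$ commutes with $\Ad\cU(R_J)$.

Let $s\in R_J$ be a self-adjoint unitary of trace zero. The vectors of $\cK_0$ fixed by $\cU(\{s\}'\cap R_J)$ are the multiples of $s$. So $s$ is an eigenvector of $T_0$. The unitary conjugates of $s$ span a dense subspace of $\cK_0$, and hence $T_0$ is scalar.

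\smallskip\noindent\emph{Step 2. The span of $\cW\cK$ is dense in $\cH$.}

The space $\cH$ is the closed span of the tensors $x=\bigotimes_{k=1}^n(x_k)_{(h_k,j_k)}$, where $n\geq1$, the positions $(h_k,j_k)$ are distinct, $x_k\in\cN_0(\lambda_k)$, $\varphi(x_k)=0$ and $\prod_k\lambda_k=1$. Fix such an $x$. Choose a set $I=\{i_1,\dots,i_n\}\subset J\setminus\{j_1,\dots,j_n\}$ with $n$ elements. Then $\bigotimes_k(x_k)_{(e,i_k)}\in\cK$. Applying a column shift, we get
$$y=\bigotimes_k(x_k)_{(h_k,i_k)}\in\cW\cK.$$
Let $V=\{h_1,\dots,h_n\}$. For $h\in V$, let $\pi_h$ be the product of the disjoint transpositions $(i_k\ j_k)$ with $h_k=h$. Put
$$\Phi=\frac1{|V|}\sum_{h\in V}E_{J\setminus I}\circ\pi_h\in\cS.$$
Denote by $x^h$ and $y^h$ the factors of $x$ and $y$ in the row $h\in V$. Then $E_{J\setminus I}\pi_h(y^h)=x^h$. For $h'\ne h$ we have $E_{J\setminus I}\pi_{h'}(y^h)=E_{J\setminus I}(y^h)=0$. Hence $\Phi^{\otimes B}(y)=|V|^{-|V|}x$, and $x\in\cW\cK$ by \eqref{second}.
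\end{proof}

\section{Untwisting cocycles}

Let $\kappa$ be an action of a group $G$ on a tracial von Neumann algebra $X$, extended entrywise to matrices. In this section a \emph{cocycle with support $p\neq0$} is a map $\eta:G\to\M_n(X)$ such that
$$\eta_{gh}=\eta_g\kappa_g(\eta_h),\qquad\eta_g\eta_g^*=p,\qquad\eta_g^*\eta_g=\kappa_g(p),$$
where $p$ is a projection. We call $\eta$ \emph{factorial} if
$$\Fix(\eta)=\{x\in p\M_n(X)p\mid\eta_g\kappa_g(x)\eta_g^*=x\text{ for all }g\in G\}$$
is a factor. We need the following variant of Popa's cocycle superrigidity theorems \cite{Po01a,Po05}. Since the base algebra is arbitrary and the state is not a trace, we give a proof, which follows his method.

\begin{proposition}\label{untwist}
Let $G_0$ be a normal property (T) subgroup of a countable group $G$, and let $\varepsilon:G_0\to B$ be an epimorphism onto an infinite group. Let $Y$ be a II$_1$ factor and $(\cB,\varphi)=(\cB_0,\varphi_0)^B$, with $\varphi_0$ almost periodic. Let $\kappa$ be the tensor product of actions of $G$ on $Y$ and on $\cB$. Assume that $G_0$ acts trivially on $Y$, and that its action on $\cB$ is built over $\varepsilon$.

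Let $\eta:G\to\M_n(Y\ot\cB_\varphi)$ be a factorial cocycle with support $p$. Then there are $\lambda$ in the point spectrum of $\varphi$, an integer $m$ and $v\in\M_{n,m}((Y\ot\cB)(\lambda))$ such that $vv^*=p$ and $g\mapsto v^*\eta_g\kappa_g(v)$ is a factorial cocycle with values in $\M_m(Y)$.
\end{proposition}

\begin{proof}
Replacing $Y$ by $\M_n(Y)$, we may assume that $n=1$.

\smallskip\noindent\emph{Step 1. The deformation.}
Let $\widetilde\cB_0=(\cB_0\ot\cB_0)\rtimes\mathbb Z/2\mathbb Z$ be the crossed product by the flip, with its canonical state. The self-adjoint unitary $f$ implementing the flip lies in the centralizer. Put $\widetilde\cB=\widetilde\cB_0^B$, and identify $\cB$ with $\cB\otimes1\subset\cB\ot\cB\subset\widetilde\cB$. The diagonal action of $G_0$ on $\cB\ot\cB$ extends to $\widetilde\cB$ by $\kappa_g(f_b)=f_{\varepsilon(g)b}$.

On $Y\ot\widetilde\cB$, let $\alpha_t=\id\otimes(\Ad e^{i\pi tf/2})^{\otimes B}$. Let $\zeta$ be the automorphism which fixes $Y\ot\cB\ot\cB$ pointwise and sends each $f_b$ to $-f_b$. These automorphisms preserve the state and commute with $\kappa(G_0)$. Also, $\zeta\alpha_t=\alpha_{-t}\zeta$, and $\alpha_1$ exchanges the two copies of $\cB$.

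Call an element $x$ of the centralizer of $Y\ot\widetilde\cB$ a \emph{$t$-intertwiner} if
$$\eta_g\kappa_g(x)\alpha_t(\eta_g)^*=x\quad\text{for all }g\in G_0.$$
Let $t\in\{0,1\}$. For a finite set $E\subset B$, the map on the left sends $\LL(Y\ot\cB\ot\cB)\prod_{b\in E}f_b$ into the corresponding space for $\varepsilon(g)E$. Nonempty sets have infinite orbits, so every $t$-intertwiner lies in $Y\ot\cB\ot\cB$. By Lemma \ref{mixing}, every $0$-intertwiner lies in $Y\ot\cB$.

As $t\to0$, the elements $p\alpha_t(p)$ tend to $p$ and almost satisfy the displayed equation. Property (T) and polar decomposition give a nonzero partial isometry $x$ which is a $t$-intertwiner, for some $t=2^{-k}$. Then $xx^*$ is a $0$-intertwiner, so it is fixed by $\zeta$. It follows that $\alpha_t(\zeta(x)^*x)$ is a nonzero partial isometry and a $2t$-intertwiner. After $k$ steps we obtain a nonzero $1$-intertwiner $x\in Y\ot\cB\ot\cB$.

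\smallskip\noindent\emph{Step 2. A finite dimensional module.}
Let $G_0$ act on the right $Y$-module $\cH=p\LL(Y\ot\cB)$ by $\xi\mapsto\eta_g\kappa_g(\xi)$. Let it act on the left $Y$-module $\cH'=\LL(Y\ot\cB)p$ by $\xi\mapsto\kappa_g(\xi)\eta_g^*$. Both are unitary representations commuting with $Y$. The element $x$ is a nonzero invariant vector in
$$p\LL(Y\ot\cB\ot\cB)\alpha_1(p)=\cH\otimes_Y\cH'.$$
View it as a $Y$-linear operator $\overline{\cH'}\to\cH$ which is Hilbert--Schmidt relative to $Y$. A spectral projection of its product with its adjoint gives a nonzero $G_0$-invariant submodule of $\cH$ of finite $Y$-dimension. By projecting it, we may assume that it lies in the closure of $p(Y\ot\cB)(\lambda)$ for a single $\lambda$.

Identify this module with $q(\mathbb C^m\otimes\LL(Y))$, where $q\in\M_m(Y)$ is a projection. Then $G_0$ acts through a homomorphism $\rho:G_0\to\cU(q\M_m(Y)q)$. The images of the columns of $q$ form a nonzero row $\xi=\xi q$ with $\eta_g\kappa_g(\xi)=\xi\rho_g$. By uniqueness of polar decomposition, the polar part of $\xi$ satisfies the same equation.

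\smallskip\noindent\emph{Step 3. Passing to $G$.}
Let $\cX$ be the set of finite rows $y$ with entries in $p(Y\ot\cB)(\lambda)$ such that $\eta_g\kappa_g(y)=y\rho_g$ for all $g\in G_0$, for some homomorphism $\rho$ from $G_0$ to the unitary matrices over $Y$. By Step 2, with $\rho_g+1-q$ in place of $\rho_g$, the set $\cX$ has a nonzero element. By Lemma \ref{mixing},
\begin{equation}\label{entries}
y^*y'\text{ has entries in }Y\quad\text{for all }y,y'\in\cX.
\end{equation}
The set $\cX$ is stable under taking polar parts. It is stable under left multiplication by $\Fix(\eta|_{G_0})$, and this algebra contains the left supports of the elements of $\cX$. Since $G_0$ is normal, $\cX$ is also stable under $y\mapsto\eta_g\kappa_g(y)$ for every $g\in G$. The supremum of the left supports of the elements of $\cX$ is thus a nonzero central projection of $\Fix(\eta)$. So it equals $p$.

Consequently, a maximal family $(v_i)$ of nonzero partial isometries in $\cX$ with orthogonal ranges satisfies $\sum_iv_iv_i^*=p$. Concatenate them into a possibly infinite row $v$. By \eqref{entries}, $v^*\eta_g\kappa_g(v)$ has entries in $Y$ for every $g\in G$. The projection $v^*v$ has finite trace $\lambda^{-1}\tau(p)$. Since $Y$ is a factor, we may multiply $v$ on the right by a partial isometry over $Y$ and assume that it is a finite row.

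The fixed point algebra of the cocycle $v^*\eta_g\kappa_g(v)$, computed over $Y\ot\cB_\varphi$, is the factor $v^*\Fix(\eta)v$. By Lemma \ref{mixing}, it consists of matrices over $Y$. So the new cocycle is factorial.
\end{proof}

\section{Embeddings into property (T) factors with prescribed symmetries}

\subsection{The construction}
Let $Q$ and $M$ be property (T) II$_1$ factors such that
\begin{equation}\label{big}
M\text{ does not embed into any amplification of }Q.
\end{equation}
The factor $M$ is finitely generated \cite[Theorem 4.4.1]{Po86}. Exponentiating self-adjoint generators of small norm, we get finitely many generating unitaries of nonzero trace. Let $A$ be the free group on these unitaries, and $\pi:A\to\cU(M)$ the natural homomorphism.

Take $W\in\WR(A,B)$ from Theorem \ref{CIOS}(1), and $(\beta,w)$ and $(y_g)$ from Proposition \ref{CDI}. The group $B$ is perfect, so Proposition \ref{irreducible} gives an action $\sigma$ of $B\times B$ on $\cN$. The automorphisms $\beta_b\otimes\beta_h\otimes\sigma_{(b,h)}$ form a cocycle action of $B\times B$, with $2$-cocycle $w\otimes w\otimes1$. Define
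\begin{align*}
\mathcal P&=(M^B\ot M^B\ot\cN)\rtimes(B\times B),\\
L_0&=M^B\ot M^B\ot R,& P_0&=L_0\rtimes(B\times B),\\
L&=L_0\ot Q,& P&=P_0\ot Q=L\rtimes(B\times B).
\end{align*}
Then $P$ is the centralizer of the canonical state on $\mathcal P\ot Q$. Since $\beta_b$ is outer for $b\neq e$, the inclusions $L_0\subset P_0$ and $L\subset P$ are irreducible. In particular, $P_0$ and $P$ are II$_1$ factors.

Put $G=W\times W$. For $g=(g_1,g_2)\in G$, let
$$U_g=(y_{g_1}\otimes y_{g_2}\otimes1)u_{(\varepsilon(g_1),\varepsilon(g_2))}\in P_0.$$
This is a representation of $G$. Its restriction to $A^{(B)}\times A^{(B)}$ generates $M^B\ot M^B$, and it acts on $R$ through $\sigma$. Thus $U(G)$ and $R$ generate $P_0$. By Propositions \ref{criterion} and \ref{irreducible}, $P_0$ has property (T), and hence so does $P$. Since $\sigma$ is ergodic on $R$, we also have
\begin{equation}\label{fixed}
U(G)'\cap L=Q.
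\end{equation}

\begin{theorem}\label{rigidity}
Let $\theta:P\to p\M_n(P)p$ be a $*$-isomorphism. Then there are $\lambda\in F$, a $*$-isomorphism $\theta_0:Q\to q\M_m(Q)q$ and $v\in\M_{n,m}((\mathcal P\ot Q)(\lambda))$ such that
$$vv^*=p,\qquad v^*v=1\otimes q,\qquad\theta=\Ad v\circ(\id_{P_0}\otimes\theta_0).$$
\end{theorem}

\begin{proof}
Intertwining is understood inside $\M_n(P)$, and we omit the matrix amplification of the target algebra from the notation.

\smallskip\noindent\emph{Step 1. We have $\theta(L)\prec^sL$.}

Let $L_1=L\rtimes(B\times\{e\})$ and $L_2=L\rtimes(\{e\}\times B)$, and fix $i\in\{1,2\}$. Then $P$ is a cocycle crossed product of $L_i$ by $B$. Also, one of the two copies of $M^B$ splits off from $L_i$, say $L_i=M^B\ot Y_i$.

Suppose that $\theta(P_0)\prec L_i$. By (I5), $\theta(P_0)\prec M^E\ot Y_i$ for a finite set $E\subset B$. By (I1), $M^b\prec\theta(Q)$ for $b\notin E$. This contradicts \eqref{big}. Corollary \ref{solid} and (I2) therefore give $\theta(Q)\prec^sL_i$.

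Next, let $E\subset B$ be finite and nonempty. The property (T) factor $X_E=M^E\ot M^E$ commutes with one of its unitary conjugates in $P$. So Corollary \ref{solid} gives $\theta(X_E)\prec L_i$. The normalizer of $X_E$ generates an algebra containing $L$, so $\theta(X_E)\prec^sL_i$ by (I2). By (I6), this remains true after tensoring $X_E$ with a finite dimensional subfactor of $R$. By (I3), $\theta(L_0)$ is amenable relative to $L_i$.

The algebra $\theta(L_0)$ is regular in $p\M_n(P)p$. The latter is not amenable relative to $L_i$, by (I4) and because $B$ is infinite. Theorem \ref{PV} and (I2) yield $\theta(L_0)\prec^sL_i$. Now (I6) gives $\theta(L)\prec^sL_i$ for both $i$, and (I7) finishes the step.

\smallskip\noindent\emph{Step 2. Untwisting.}

We may assume that $p\in\M_n(L)$. Applying Step 1 to an amplification of $\theta^{-1}$, we also get $p\M_n(L)p\prec\theta(L)$. Two irreducible regular subfactors which intertwine into each other, and whose normalizer quotients are icc, are unitarily conjugate \cite[Lemma 8.4]{IPP05}. In our case both quotients are $B\times B$. So we may assume that $\theta(L)=p\M_n(L)p$.

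Then $\theta$ induces an automorphism $\delta$ of $B\times B$. Two nontrivial normal subgroups of an icc hyperbolic group cannot commute. Hence $\delta$ preserves or exchanges the two factors. Since $\Out(B)=\{e\}$, after conjugating $\theta$ by a canonical unitary we may assume that $\delta$ is the identity or the flip. Denote also by $\delta$ the identity or the flip of $G$, respectively. Then
$$\theta(U_{\delta(g)})=\eta_gU_g\quad\text{for all }g\in G,$$
where $\eta:G\to\M_n(L)$ is a cocycle with support $p$ for $\kappa=\Ad U$. By \eqref{fixed}, $\Fix(\eta)=\theta(Q)$, so $\eta$ is factorial.

We apply Proposition \ref{untwist} twice. First take
$$G_0=\{e\}\times W,\qquad Y=M^B\ot Q,\qquad\cB=M^B\ot\cN=(M\ot\cN_0^J)^B,$$
with the first copy of $M^B$ in $Y$ and the second in $\cB$. Here the point spectrum is $F$. Then apply it to the resulting cocycle with
$$G_0=W\times\{e\},\qquad Y=Q,\qquad\cB=M^B.$$
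Here the point spectrum is $\{1\}$. Let $v$ be the product of the two partial isometries. Its entries lie in $(M^B\ot M^B\ot\cN\ot Q)(\lambda)$ for some $\lambda\in F$. We have $vv^*=p$ and $q:=v^*v\in\M_m(Q)$. Put $Q_1=q\M_m(Q)q$. Then $\theta_1=\Ad v^*\circ\theta$ is an isomorphism $P\to P_0\ot Q_1$, and
\begin{equation}\label{standard}
\theta_1(L)=L_0\ot Q_1,\qquad\theta_1(U_{\delta(g)})=U_g\otimes\rho_g\quad\text{for all }g\in G,
\end{equation}
for a homomorphism $\rho:G\to\cU(Q_1)$.

\smallskip\noindent\emph{Step 3. The map $\theta_1$ is the identity on $P_0$.}

Let $g$ be a free generator of one of the copies of $A$ in $A^{(B)}\times A^{(B)}$. Then $\tau(U_{\delta(g)})=\tau(U_g)\ne0$. By \eqref{standard}, $\rho_g$ has normalized trace $1$, so $\rho_g=q$. It follows that $\theta_1$ maps $M^B\ot M^B$ onto itself. Taking relative commutants in \eqref{standard} gives $\theta_1(R\ot Q)=R\ot Q_1$.

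The algebra $\theta_1(Q)\subset R\ot Q_1$ commutes with $U_g\otimes\rho_g$ for $g\in\{e\}\times W$. By Lemma \ref{mixing}, $\theta_1(Q)\subset Q_1$. Hence
$$\theta_1(R)=\theta_1(Q)'\cap(R\ot Q_1)\supset R.$$
The unitaries $U_g\otimes\rho_g$ normalize $R$, and they act irreducibly on $\LL(\theta_1(R))\ominus\mathbb C1$. So $\theta_1(R)=R$, and consequently $\theta_1(Q)=Q_1$. Thus each $\rho_g$ commutes with $Q_1$ and is scalar. As $G$ is perfect, $\rho$ is trivial.

Now $\theta_1|_R$ conjugates $\sigma\circ\delta$ to $\sigma$. The action of $\{e\}\times B$ on $R$ is mixing. The action of $B\times\{e\}$ is not: by Proposition \ref{irreducible}(2), an infinite subgroup fixes a whole column pointwise. So $\delta$ is not the flip, and $\theta_1(U_g)=U_g$ for all $g\in G$.

By Schur's lemma, $\theta_1$ acts on $\LL(R)\ominus\mathbb C1$ as a scalar $c\ne0$. Evaluating on a unitary $a$ with $\tau(a)=\tau(a^2)=0$ gives $c^2=c$, so $c=1$. Thus $\theta_1$ fixes $R$ and $U(G)$ pointwise, and $\theta_1=\id_{P_0}\otimes\theta_0$ with $\theta_0=\theta_1|_Q$. It remains to absorb into $v$ the unitaries of $\M_n(P)$ by which we conjugated in Step 2.
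\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $M_0$ be a separable tracial von Neumann algebra. By Theorem \ref{CIOS}(3), there is a property (T) II$_1$ factor $Q$ with $\Out(Q)\cong\Gamma$ and $\cF(Q)=\{1\}$. Every amplification of $Q$ embeds into the tensor product of $Q$ with the hyperfinite II$_1$ factor. By Ozawa's theorem \cite{Oz02}, some separable II$_1$ factor $M_1$ does not embed into this tensor product. By \cite[Theorem A]{CDI22}, $M_0\ot M_1$ embeds into a property (T) II$_1$ factor $M$. Then \eqref{big} holds. The factor $P$ constructed above has property (T) and contains $M_0$.

For $\lambda\in F$, choose a nonzero partial isometry $v\in\cN(\lambda)$. Since $P$ is the centralizer of $\mathcal P\ot Q$, the map $\Ad v$ is an isomorphism from $v^*vPv^*v$ onto $vv^*Pvv^*$. As $\tau(vv^*)=\lambda\tau(v^*v)$, we get $F\subset\cF(P)$.

Conversely, let $\theta:P\to p\M_n(P)p$ be an isomorphism, and apply Theorem \ref{rigidity}. Since $\cF(Q)=\{1\}$, we have $(\operatorname{Tr}\otimes\tau)(q)=1$. Hence $(\operatorname{Tr}\otimes\tau)(p)=\lambda\in F$. This proves that $\cF(P)=F$.

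If $\theta$ is an automorphism of $P$, then $\lambda=1$, so $v$ has entries in $P$. Since $q$ is equivalent over $Q$ to $1_Q$, we may take $m=1$, $q=1$ and $v\in\cU(P)$. So the homomorphism $\Out(Q)\to\Out(P)$ induced by $\theta_0\mapsto\id\otimes\theta_0$ is onto. It is injective, because a unitary implementing $\id\otimes\theta_0$ lies in $P_0'\cap P=Q$. Therefore $\Out(P)\cong\Gamma$.\qed

\subsection{Proof of Corollary \ref{B}}
Countability is necessary by Connes' theorem, and sufficient by Theorem \ref{A}.\qed

\end{document}
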